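\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\vac}{\text{ vacant}}

\begin{document}

\title{The Threshold for Two-Dimensional Bootstrap Percolation up to the Critical Window}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $I(L,p)$ be the probability that two-neighbour bootstrap percolation with initial density $p$ fills an $L$ by $L$ square. We find explicit constants $\lambda_2,\lambda_3,\lambda_4$ such that, as $p\to0$, the function
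$$\Lambda(p)=\frac{\pi^2}{18p}-\frac{\lambda_2}{p^{1/2}}+\frac{\lambda_3}{p^{1/4}}+\lambda_4\log\frac1p$$
has the following property: $I(L,p)\to1$ if and only if $\log L-\Lambda(p)\to\infty$, and $I(L,p)\to0$ if and only if $\log L-\Lambda(p)\to-\infty$. Holroyd's theorem gives the first term of $\Lambda$, and the best previous error term was larger than the third. We also show that the critical window in $p$ has width of order $(\log L)^{-2}$, with a Gumbel profile. This answers a question of Gravner and Holroyd.
\end{abstract}

\section{Introduction}

Let each site of $\mathbb Z^2$ be \emph{occupied} with probability $p$, independently, and let $X$ be the set of occupied sites. For $Y\subseteq\mathbb Z^2$, let $\langle Y\rangle$ be the smallest superset of $Y$ that contains every site having two or more of its four neighbours in it. A rectangle $R$ is \emph{internally spanned} if $\langle X\cap R\rangle=R$. We write $I(L,p)$ for the probability of this event when $R$ is an $L$ by $L$ square.

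Put $\lambda=\pi^2/18$. Holroyd \cite{H} proved that, as $p\to0$ and $L\to\infty$,
\begin{equation}\label{holroyd}
I(L,p)\to1\ \text{ if }\liminf p\log L>\lambda,\qquad I(L,p)\to0\ \text{ if }\limsup p\log L<\lambda .
\end{equation}
We replace these conditions by necessary and sufficient ones. Define
$$\Lambda(p)=\frac{\lambda}{p}-\frac{\lambda_2}{p^{1/2}}+\frac{\lambda_3}{p^{1/4}}+\lambda_4\log\frac1p,$$
where
\begin{align*}
\lambda_2&=\sqrt{2+\sqrt2}\int_0^1\frac{\sqrt{3-r}}{1-r+r^2}\,dr\approx3.5273,\\
\lambda_3&=\frac1{\sqrt8\,(2+\sqrt2)^{1/4}}\int_0^1\Big(\frac{4-r+r^2}{r(1-r)(1-r+r^2)}\Big)^{1/2}\frac{dr}{(3-r)^{1/4}}\approx1.3762,\\
\lambda_4&=\frac{606+97\sqrt2}{384}\approx1.9354 .
\end{align*}
The notation $\asymp$ means equality up to constant factors.

\begin{thm}\label{main}
There is a function $\varrho(p)\asymp e^{-2\Lambda(p)}$ such that
$$\sup_{L\ge1}\Big|I(L,p)-\big(1-e^{-L^2\varrho(p)}\big)\Big|\to0\qquad\text{as }p\to0 .$$
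In particular, for any sequences $L_n$ and $p_n\to0$:
\begin{enumerate}
\item[(i)] $I(L_n,p_n)\to1$ if and only if $\log L_n-\Lambda(p_n)\to\infty$;
\item[(ii)] $I(L_n,p_n)\to0$ if and only if $\log L_n-\Lambda(p_n)\to-\infty$.
\end{enumerate}
\end{thm}

Let $p_c=p_c(L)$ be the solution of $I(L,p_c)=1/2$.

\begin{thm}\label{window}
As $L\to\infty$,
$$p_c=\frac{\lambda}{\log L}-\frac{\lambda_2\lambda^{1/2}}{(\log L)^{3/2}}+\frac{\lambda_3\lambda^{3/4}}{(\log L)^{7/4}}+\frac{\lambda_4\lambda\log\log L+O(1)}{(\log L)^2},$$
and for every real $t$,
$$I\Big(L,\;p_c+\frac{\lambda t}{2(\log L)^2}\Big)\to1-2^{-e^t}.$$
\end{thm}

Both theorems follow from an estimate for much smaller regions. Let $\cD(Q,k)$ be the event that $Q$ contains an internally spanned rectangle with a side of length at least $k$.

\begin{thm}\label{droplet}
Let $p$ be small, let $k\ge p^{-1}\log(1/p)$, and let $Q$ be a rectangle with both sides in $[4k,p^{-2}]$. Then, uniformly in $k$ and $Q$,
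$$\PP(\cD(Q,k))\asymp|Q|\,e^{-2\Lambda(p)}.$$
\end{thm}

Aizenman and Lebowitz \cite{AL} found the order of $p_c$. After (\ref{holroyd}), the second term was bounded by Gravner and Holroyd \cite{GH} and by Gravner, Holroyd and Morris \cite{GHM}. Its order was determined by Hartarsky and Morris \cite{HM}.

The closest earlier work is that of Hartarsky and Teixeira \cite{HT}. They study the time at which the origin becomes active, which agrees with the critical value of $L$ up to a power of $p$. They compare it with the corresponding time in the local model of \cite{GHloc}, losing a factor $\exp(\log^C(1/p))$. They then obtain the first two terms of its logarithm, with error $O(p^{-1/3}\log^2(1/p))$. This is done in full for the related Frob\"ose model; for the present model, one of the two bounds is proved in detail. Their computations \cite{HT2} suggest an exponent near $0.2$ for the third term in the Frob\"ose model.

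One discrepancy should be pointed out. The second constant for the present model is quoted in \cite[Theorem 1.3]{HT} as $7.0545$, which is $2\lambda_2$. By Theorem \ref{main} this number is the coefficient of $p^{-1/2}$ in $\log\varrho$, and not in the logarithm of the critical length. We believe the difference is a slip of normalisation there. No result of \cite{HT} is used below. As an informal check, solving $\Lambda(p)=\log L$ at $L=28800$ gives $p\log L\approx0.256$, while simulations up to that size gave $0.245\pm0.015$ \cite{ASA}.

Balogh and Bollob\'as \cite{BB} showed that the window in $p$ has width $O(\log\log L/(\log L)^2)$. Gravner and Holroyd \cite{GH} found the order of the window when $L$ varies instead, and asked whether the window in $p$ has order $(\log L)^{-2}$. Theorem \ref{window} shows that it does. We do not prove that the bounded function $\log\varrho(p)+2\Lambda(p)$ converges, and we do not treat the modified model of \cite{H}.

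Sections \ref{sint} and \ref{sbasic} contain preliminaries, and Section \ref{smeta} derives Theorems \ref{main} and \ref{window} from Theorem \ref{droplet}. Sections \ref{sid}--\ref{smerge} develop the tools for Theorem \ref{droplet}, which is proved in Sections \ref{supper} and \ref{slower}.

The idea is as follows. A droplet usually grows by absorbing one occupied site at a time. It stops when its frame, the set of sites within distance two, is vacant. A change of measure shows that the law of the final rectangle satisfies an exact linear relation, involving an explicit difference operator $\cL$ in the two side lengths. So it suffices to find functions $\Psi$ for which $\cL\Psi$ has a definite sign.

We construct these functions by the classical WKB method. The leading order is Holroyd's variational problem, which gives $\lambda$. At the next order, the largest root of a quartic gives $\lambda_2$. The difference between the side lengths then behaves like a harmonic oscillator, whose ground state energy gives $\lambda_3$. One further correction gives $\lambda_4$, and what remains is summable. Finally, an induction shows that merging with other droplets changes the answer by at most a constant factor.

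Frames, and the principle that local growth dominates, are taken from \cite{GHloc,HM,HT}. The number $2+\sqrt2$ first appeared in \cite{HT}, as an eigenvalue for a Markov chain of frames. A nearly linear equation of a different kind is used in \cite{EST} to count minimal spanning sets in a triangular model.

\section{Integrals}\label{sint}

Put $q=-\log(1-p)$ and $\tau=2+\sqrt2$. The constants $C,c>0$, and those implicit in $O(\cdot)$, $\lesssim$ and $\asymp$, never depend on $p$ or on the rectangles involved. We take $p$ small after all constants have been fixed.

As in \cite{H}, let $g(z)=-\log\beta(1-e^{-z})$, where $\beta(u)=\frac12(u+\sqrt{u(4-3u)})$. This function is positive, decreasing and convex, and $\int_0^\infty g=\lambda$ \cite[Section 2]{H}. We use the substitution from the proof of that identity: define $r=r(z)\in(0,1)$ by $e^z-1=r^2/(1-r)$. Then
\begin{gather*}
e^{-z}=\frac{1-r}{1-r+r^2},\qquad e^{g}=\frac{1-r+r^2}{r},\qquad \frac{dz}{dr}=\frac{r(2-r)}{(1-r)(1-r+r^2)},\\
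-g'=\frac{(1-r)^2(1+r)}{r^2(2-r)},\qquad g''=\frac{(1-r)^2(4-r+r^2)(1-r+r^2)}{r^4(2-r)^3}.
\end{gather*}
Note that $r\asymp\min\{\sqrt z,1\}$ and $1-r\asymp e^{-z}$. Thus $g(z)=-\frac12\log\min\{z,1\}+O(1)$, and $g(z)\asymp e^{-2z}$ for $z\ge1$. Also $|g^{(j)}(z)|\lesssim e^{-2z}\min\{z,1\}^{-j}$ for each $j\ge1$.

The variable $n\ge2$ will be a semi-perimeter. With $z=qn/2$ and $\ell=\min\{n,1/q\}$, define the following functions of $n$:
\begin{gather*}
\gamma=-qg'(z),\qquad \kappa=\frac{q(1-r)^4}{r^2(2-r)^2},\qquad w=\gamma+\kappa=\frac{q(1-r)^2(3-r)}{r^2(2-r)^2},\qquad h=\sqrt{\tau w},\\
v=\tfrac14q^2g''(z),\qquad\omega=\sqrt{v/(2h)},\qquad W=(2h\omega)^{-1/2},\qquad\eps=\omega/h,\qquad\eta=\eps^3+\sqrt q .
\end{gather*}
Call a positive function $F(n)$ \emph{regular} if $|F^{(j)}|\lesssim F\ell^{-j}$ for each $j$. Since $dr/dn\asymp r(1-r)/\ell$, the formulas in $r$ show that all these functions are regular. They also give
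\begin{equation}\label{orders}
\begin{gathered}
h\asymp e^{-z}\ell^{-1/2},\qquad \eps\asymp(e^{-2z}\ell)^{-1/4},\qquad h+\sqrt q\lesssim\ell^{-1/2}\lesssim\eps^2,\\
\gamma\asymp h^2,\qquad 1/\ell\asymp\eps^2h,\qquad 1/W\asymp\eps^{1/2}h,\qquad v\asymp\eps^2h^3 .
\end{gathered}
\end{equation}
Let $n_1=q^{-1}\log(1/q)$. Then $\eps$ is small when $n$ and $q(n_1-n)$ are both large. With primes denoting $d/dn$, set
$$\theta=\frac{W'}{2W}+\Big(\sqrt2+\frac32\Big)\frac{h'}h+\Big(\sqrt2\,\tau-\frac38\Big)\frac{\omega^2}h-2\gamma,\qquad\mu_0=h-\omega+\theta .$$
We have $|\theta^{(j)}|\lesssim\ell^{-1-j}$ and $\mu_0\ge-C/\ell$.

\begin{prop}\label{integrals}
The number $\rho=\exp\big(-2\lambda/q+\int_2^{n_1}\mu_0\big)$ satisfies $\rho\asymp e^{-2\Lambda(p)}$.
\end{prop}

\begin{proof}
Change variable to $r$. The endpoints satisfy $r\asymp\sqrt q$ and $1-r\asymp\sqrt q$. The integrands obtained from $h$ and $\omega$ are those defining $\lambda_2$ and $\lambda_3$, so
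$$\int_2^{n_1}h=2\lambda_2q^{-1/2}+O(1),\qquad\int_2^{n_1}\omega=2\lambda_3q^{-1/4}+O(1).$$
Between the endpoints, $W$ goes from order $1$ to order $1/q$, and $h$ from order $1$ to order $q$. Moreover $\int_2^{n_1}2\gamma=2\log(1/q)+O(1)$, and
$$\int_2^{n_1}\frac{\omega^2}h\,dn=\frac1{4\tau}\int\frac{4-r+r^2}{r(1-r)(3-r)}\,dr=\frac5{12\tau}\log\frac1q+O(1).$$
Up to $O(1)$, the integral of $\theta$ is therefore $\log(1/q)$ times
$$\frac12-\Big(\sqrt2+\frac32\Big)+\Big(\sqrt2\,\tau-\frac38\Big)\frac5{12\tau}-2=-2\lambda_4 .$$
Finally, $1/q=1/p+O(1)$.
\end{proof}

The next inequality will show that merging is expensive. Write
$$\Gamma(n)=2g(qn/2)-g(qn),\qquad\ell'=\min\{n',1/q\}.$$

\begin{lemma}\label{slack}
If $2\le n'\le n$, then
$$\int_0^{n'}\big[g(qj/2)-\Gamma(n+j)\big]\,dj\ge c\int_0^{\ell'}\log(1+\ell/j)\,dj .$$
\end{lemma}

\begin{proof}
We have $z|g'(z)|=\frac z{e^z-1}\cdot\frac{1-r^2}{2-r}$. The first factor decreases. The second rises from $1/2$ to $4-2\sqrt3<0.55$ and then decreases. So $z|g'(z)|$ never exceeds $1.1$ times an earlier value.

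Put $\Delta(j)=g(qj/2)-g(q(n+j)/2)$. Integrating against $dz/z$ gives
$$g(q(n+j)/2)-g(q(n+j))\le\frac{1.1\log2}{\log(1+n/j)}\,\Delta(j).$$
The integrand in the lemma is thus at least $0.3\Delta(j)$ for $j\le n/2$, and at least $-0.1\Delta(j)$ for $j\le n$. Since $\Delta$ decreases, the integral is at least $0.1\int_0^{n'}\Delta$. Lastly, $|g'(z)|\ge c/z$ on $(0,1]$, so $\Delta(j)\ge c\log(1+\ell/j)$ for $j\le\ell'$.
\end{proof}

\section{Basic Notation and Results}\label{sbasic}

Distances are measured in the $\ell^1$ norm. A set is \emph{vacant} if it has no occupied site. For a rectangle $S$ of width $a$ and height $b$, let $\phi(S)=a+b$, and let $F(S)$ be the probability that $S$ is internally spanned. The \emph{frame} $\partial S$ is the set of sites at distance $1$ or $2$ from $S$. It consists of two lines along each side, together with four corner sites. Let $S\vee S'$ be the smallest rectangle containing $S\cup S'$.

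We use the FKG and BK inequalities \cite{G}, and the following standard facts from \cite{AL} and \cite[Sections 3, 5, 8]{H}.
\begin{enumerate}
\item[(a)] If $S,S'$ are within distance $2$, then $\langle S\cup S'\rangle=S\vee S'$ and $\phi(S\vee S')\le\phi(S)+\phi(S')$. For finite $Y$, the set $\langle Y\rangle$ is a union of rectangles at mutual distances greater than $2$, each spanned by the sites of $Y$ in it.
\item[(b)] If $\langle Y\rangle=S$, then $|Y|\ge\phi(S)/2$, and $Y$ meets the first and last row and column of $S$.
\item[(c)] An internally spanned rectangle with more than one site equals $\langle R'\cup R''\rangle$ for two strictly smaller internally spanned rectangles $R',R''$. If its long side is at least $2k+1$, it contains an internally spanned rectangle with long side in $[k,2k+1]$.
\item[(d)] A sequence of $m$ disjoint lines of $b$ sites is \emph{traversable} if the last line is not vacant and no two consecutive lines are vacant. This has probability at least $(1-e^{-qb})e^{-mg(qb)}$.
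\end{enumerate}

Start from a rectangle $S$, and repeatedly replace the current rectangle $R$ by $R\vee\{\bx\}$, for an occupied site $\bx\in\partial R$. If this stops, the result is the smallest rectangle containing $S$ whose frame is vacant. We call it the \emph{local cluster} $\cC(S)$. Otherwise we say that $\cC(S)$ is infinite, and put $\phi(\cC(S))=\infty$. The event $\{\cC(S)=R\}$ depends only on the sites of $(R\cup\partial R)\setminus S$.

A \emph{merge} is a pair of rectangles $(S,S')$ within distance $2$, with $S'\not\subseteq S$ and $\phi(S')\le\phi(S)$. It \emph{occurs} if $S$ is internally spanned, $\partial S$ is vacant, and $S'$ is spanned by the occupied sites of $S'\setminus(S\cup\partial S)$. Let $F(S'|S)\le F(S')$ be the probability of the last event.

\begin{lemma}\label{chain}
Let $R$ be internally spanned. There are an occupied site $\bx\in R$ and a finite sequence
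$$S_1=\cC(\bx),\qquad S_{i+1}=\cC(S_i\vee S_i'),$$
in which each $(S_i,S_i')$ is an occurring merge with $S_i'\subseteq R$, and the last term is infinite or contains $R$. If $\partial R$ is vacant, the last term is $R$.
\end{lemma}

\begin{proof}
Apply (c) repeatedly, always following the rectangle of larger semi-perimeter. This gives $\{\bx\}=R_0\subset R_1\subset\dots\subset R_m=R$, where $R_{j+1}=\langle R_j\cup R_j'\rangle$, the rectangle $R_j'$ is internally spanned, and $\phi(R_j')\le\phi(R_j)$.

Suppose $S_i$ is finite and does not contain $R$. Take the largest $j$ with $R_j\subseteq S_i$, and let $Y=(X\cap R_j')\setminus S_i$. If $\langle Y\rangle$ were at distance greater than $2$ from $S_i$, then $S_i\cup\langle Y\rangle$ would be closed under the bootstrap rule. It would contain the connected set $R_{j+1}$, forcing $R_{j+1}\subseteq S_i$. So one of the rectangles of $\langle Y\rangle$ is within distance $2$ of $S_i$. We take it as $S_i'$, noting that $\phi(S_i')\le\phi(R_j')\le\phi(S_i)$.

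Each step adds a new site of $R$, so the sequence ends. If $\partial R$ is vacant, it never leaves $R$.
\end{proof}

\section{Metastability}\label{smeta}

Here we assume Theorem \ref{droplet}. Let $k=\lceil p^{-1.1}\rceil$ and $m=\lceil p^{-1.2}\rceil$, and let $Q$ be an $m$ by $m$ square. For a density $p'\in[p/2,2p]$, put
$$\varrho_p(p')=m^{-2}\,\PP_{p'}(\cD(Q,k))\asymp e^{-2\Lambda(p')},$$
and define $\varrho(p)=\varrho_p(p)$.

\begin{proof}[Proof of Theorem \ref{main}]
We show that, uniformly in $L$ and in $p'\in[p/2,2p]$,
\begin{equation}\label{poisson}
I(L,p')=1-e^{-M}+o(1),\qquad\text{where }M=L^2\varrho_p(p').
\end{equation}
By (\ref{holroyd}) we may assume that $0.1\le p\log L\le2$. Place $\lfloor L/m\rfloor^2$ disjoint translates of $Q$, called blocks, in a grid inside the square.

If the square is internally spanned, then by (c) it contains an internally spanned rectangle with long side in $[k,2k+1]$. This rectangle lies in a block, or in one of $O(L^2/m^2)$ strips of size $5k$ by $2m$ along the grid lines, or in one of $O(L/m)$ squares of side $3m$ along the boundary. By Theorem \ref{droplet}, the last two cases have probability $o(M)$. So $I(L,p')\le1-e^{-M}+o(1)+o(M)$. This proves the upper bound, which is trivial when $M\to\infty$.

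For a block $Q'$, let $H(Q')$ be the event that no row or column segment of $k$ sites within distance $3p^{-3}$ of $Q'$ is vacant. It has probability $1-o(1)$. By FKG, $\cD(Q',k)\setminus H(Q')$ has probability $o(m^2\varrho_p(p'))$. Fix $M_0$, and use at most $M_0/(m^2\varrho_p(p'))$ of the blocks. With probability at least $1-e^{-\min\{M,M_0\}}-o(1)$, both events hold for one of them. The droplet in that block then grows, inside the large square, to a square of side $\lceil p^{-3}\rceil$. With probability $1-o(1)$, no segment of that length in the large square is vacant, and then the growth continues until the square is full. Letting $M_0\to\infty$ gives (\ref{poisson}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{window}]
Let $p=p_c(L)$. Theorem \ref{main} gives $L^2\varrho(p)\to\log2$. Hence $\log L=\Lambda(p)+O(1)$, and solving for $p$ gives the expansion.

Regard $\log\varrho_p(p')$ as a function of $s=\log(p'/(1-p'))$. Adding $m^2\log(1+e^s)$ turns it into the logarithm of a positive combination of the functions $e^{js}$, which is convex. So its second derivative is at least $-Cp^{-1.4}$. Its first derivative therefore lies between its left and right difference quotients with step $p^{0.7}$, up to an error $O(p^{-0.7})$.

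Since $\log\varrho_p=-2\Lambda+O(1)$, both quotients are $(2\lambda+o(1))/p$ when $p'\sim p$. Consequently
$$\log\varrho_p\big(p+tp^2/(2\lambda)\big)-\log\varrho_p(p)\to t,$$
uniformly for bounded $t$. Now use (\ref{poisson}) and $p\sim\lambda/\log L$.
\end{proof}

\section{An Exact Identity}\label{sid}

Let $\Phi(a,b)$ be a function of the side lengths, which we also view as a function of rectangles. Call it \emph{decaying} if it tends to zero exponentially in $a+b$, at a rate that may depend on $p$. Let $T_1$ and $T_2$ be the shifts $a\mapsto a+1$ and $b\mapsto b+1$.

For decaying $\Phi$, put $\psi=(1-T_1)^2(1-T_2)^2\Phi$. Summing over the positions of the four sides gives $\Phi(S)=\sum_{R\supseteq S}\psi(R)$. For $S\subseteq\tilde S$, define
$$\cM\Phi(S,\tilde S)=\sum_{R\supseteq\tilde S}e^{-q|\partial S\cap R|}\psi(R),\qquad\cL\Phi(S)=\cM\Phi(S,S),\qquad\varphi_\Phi(S)=e^{q|\partial S|}\cL\Phi(S).$$
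We set $\varphi_\Phi=0$ on infinite clusters.

\begin{prop}\label{identity}
If $\Phi$ is decaying and $S\subseteq\tilde S$, then
$$\EE\,\varphi_\Phi(\cC(S))=\Phi(S),\qquad\EE\big[\varphi_\Phi(\cC(\tilde S));\ \partial S\vac\big]=\cM\Phi(S,\tilde S).$$
\end{prop}

\begin{proof}
Fix $R\supseteq\tilde S$, and let $\PP^R$ be the law in which all sites outside $R$ are made vacant. Under $\PP^R$ we have $\cC(\tilde S)\subseteq R$.

For $\tilde S\subseteq U\subseteq R$, let $H_U=\{\cC(\tilde S)=U,\ \partial S\vac\}$. This event depends only on $U\cup\partial U$, and it forces $\partial U$ to be vacant. Hence $\PP^R(H_U)=e^{q|\partial U\setminus R|}\PP(H_U)$. Summing over $U$,
$$\sum_{\tilde S\subseteq U\subseteq R}\PP(H_U)\,e^{q|\partial U|}\,e^{-q|\partial U\cap R|}=\PP^R(\partial S\vac)=e^{-q|\partial S\cap R|}.$$
Multiply by $\psi(R)$ and sum over $R$. The double sum converges absolutely, and this is the second identity. The first is proved in the same way, with $\tilde S=S$ and without the condition on $\partial S$.
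\end{proof}

We next compute the operators. Let $S$ have sides $(a,b)$, and write
$$x=qa,\qquad y=qb,\qquad n=a+b,\qquad d=a-b,\qquad y_*=\min\{x,y\}.$$
If $R$ extends $i$ steps beyond the east side of $S$, that side contributes $e^{-y\min\{i,2\}}$ to $e^{-q|\partial S\cap R|}$. A corner contributes $1-p$ if $R$ extends beyond both adjacent sides, and $1$ otherwise. For the east or west side put $T=T_1$, and let $Y_j=(1-T)\sum_{i\ge j}e^{-y\min\{i,2\}}T^i$. Explicitly,
\begin{align*}
A:=Y_0&=1-(1-e^{-y})T-e^{-y}(1-e^{-y})T^2=1-T+B,\\
B:=Y_1&=e^{-y}T(1-T)+e^{-2y}T^2,\\
Y_j&=e^{-2y}T^j\qquad(j\ge2).
\end{align*}
For the other two sides use $T_2$ and $x$. Coefficients are always frozen at $S$, so all these operators commute.

Expanding the corner factors gives the following \emph{product formula}. The quantity $\cM\Phi(S,\tilde S)$ is a sum over the sets of corners. A set of $i$ corners contributes $(-p)^i$ times a product of four operators $Y_j$, applied to $\Phi$ at $S$. Here $j$ is the amount by which $\tilde S$ extends beyond the side, except that $A$ becomes $B$ on sides touching a chosen corner. Each corner touches two sides, so every such replacement comes with a factor $\sqrt p$. In particular,
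\begin{equation}\label{L}
\cL=A_1^2A_2^2-4pA_1A_2B_1B_2+2p^2B_1B_2(A_1B_2+B_1A_2)+(2p^2-4p^3+p^4)B_1^2B_2^2 ,
\end{equation}
where the subscripts refer to $T_1$ and $T_2$.

We record two consequences. If $\Phi=1$ at every point used by the product formula, then $\cM\Phi(S,\tilde S)=e^{-q|\partial S|}$. If the derivatives of $\Phi$ of each order $j\le4$ are $O(q^j)$ on $[a,a+4]\times[b,b+4]$, then
\begin{equation}\label{flat}
|\cL\Phi(S)|\lesssim(q+e^{-2y_*})^4 .
\end{equation}

\section{Test Functions}\label{stest}

All functions in this section are defined for real $a,b\ge1$. Recall that $z=qn/2=(x+y)/2$. Let $G(z)=\int_0^zg$, and put
$$E=\frac{4G(z)-G(x)-G(y)}q,\qquad V=g(x)+g(y)-2g(z),\qquad\xi=\frac dW .$$
Then $\partial_aE=g(y)-V$ and $\partial_bE=g(x)-V$. Thus $dE$ differs from the form $g(y)\,da+g(x)\,db$ of \cite{H} by $V\,dn$. Since $g$ is decreasing,
\begin{equation}\label{E}
2G(z)/q\le E\le4\lambda/q,\qquad\partial_aE,\ \partial_bE\le\Gamma(n).
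\end{equation}
By convexity, $V$ is non-negative and increases with $|d|$. For $|d|\le\ell/2$ we have $V=\omega\xi^2(1+O(d^2/\ell^2))$. With $\ell_*=\min\{a,b,1/q\}$, the asymptotics of $g$ give
\begin{equation}\label{V}
\ell/\ell_*\lesssim e^{2V},\qquad e^{-2y_*}\lesssim V+e^{-2z}.
\end{equation}

Let $J(\xi)$ be the even quartic polynomial with $J(0)=0$ and
\begin{equation}\label{J}
\omega\,(2\xi\,\partial_\xi J-\partial_\xi^2J)=\frac{W'}W\Big(\xi^2-\frac12\Big)-\frac{\omega^2}{2h}\Big((\xi^2-1)^2-\frac34\Big).
\end{equation}
It exists because the right side integrates to zero against $e^{-\xi^2}$. The $j$th derivatives of its coefficients with respect to $n$ are $O(\eps\ell^{-j})$.

Fix a smooth non-increasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large constant $K_0$, let
$$u_0=\chi(\eps\xi^2)(1+J(\xi))e^{-\xi^2/2},\qquad f=K_0\eta/\eps,\qquad u=u_0+f .$$
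We have $u_0\ge-C\eps^2$, so $u_0\ge-f/2$ if $K_0$ is large. Write $\bar h=h+1/\ell$. For each $j$,
\begin{equation}\label{uder}
|\nabla^ju_0|+|\nabla^jf|\lesssim(\eps^{1/4}h+1/\ell)^j\,u\lesssim\bar h^j u .
\end{equation}
Indeed, for $\eps\gtrsim1$ this follows at once from (\ref{orders}). For small $\eps$ and $|\xi|\le\log(1/\eps)$, differentiating in $\xi$ costs only powers of $\log(1/\eps)$. For larger $|\xi|$, the function $u_0$ and its $\xi$-derivatives are $O(\eps^{10})$.

For functions $\nu(n)$ and $U(a,b)$, write
$$\Psi[\nu,U]=U\exp\Big(E-\int_2^n(\mu_0+\nu)\Big).$$
Let $c_0$ be a small constant and $K$ a large one. Our first test function is $\Psi=\Psi[\nu,u]$, where
$$\nu=\nu_0+K\nu_1,\qquad\nu_0=c_0\log(1+Kn^{-5/4}),\qquad\nu_1=\sqrt q\,h+q(1+e^{-qn}/q)^{-1/4}.$$
It is positive and decaying. Until the end of Section \ref{smerge}, constants do not depend on $K$.

We have $|\nu_0'|\le2c_0/n$, and $|\nu_0^{(j)}|\lesssim\min\{\nu_0,1\}n^{-j}$ for $j\ge1$. The function $\nu_1$ is regular, $\nu_1\lesssim\sqrt q$, and $\int_2^{n_1+3/q}\nu_1\lesssim1$. Considering $n\le1/q$ and $n\ge1/q$ separately in (\ref{orders}) gives
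\begin{equation}\label{nu}
\nu\gtrsim(\log K)\min\{\eta h,1/\ell\}.
\end{equation}
Hence $\mu_0+\nu\gtrsim\bar h$ when $K$ is large.

The purpose of this section is to prove the following two propositions.

\begin{prop}\label{super}
Let $\bar s=\min\{V+\mu_0+\nu,1\}$. If $K$ is large, then for all $a,b\ge1$,
$$\cL\Psi\gtrsim\min\{1,\eps^3\}\,\bar s^4\,\Psi\gtrsim\ell^{-3/4}\,\bar s^4\,\Psi\gtrsim\ell^{-5}\Psi .$$
\end{prop}

\begin{prop}\label{sub}
There are an integer constant $K_2$ and a decaying function $\Psi^-$ such that $\Psi^-(K_2,K_2)\gtrsim q^{-K_2}$ and
$$\cL\Psi^-(S)\le Cq^4\rho^{-1}\mathbf 1[S\in\cW]\qquad\text{whenever }\phi(S)\ge2K_2 .$$
Here $\cW$ is the set of rectangles with both sides within $C/q$ of $n_1/2$.
\end{prop}

The \emph{symbol} of an operator is the function obtained by substituting $T_1=e^{g(y)-s_1}$ and $T_2=e^{g(x)-s_2}$. The symbols of $A$ and $B$ are
\begin{equation}\label{AB}
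A=1-re^{-s}-(1-r)e^{-2s},\qquad B=(1-r)(e^{-s}/r-e^{-2s}),
\end{equation}
where $(r,s)$ is $(r(y),s_1)$ or $(r(x),s_2)$. Multiplying the coefficient of each $T_1^iT_2^j$ by $i$, or by $j$, amounts to applying $-\partial_1$, or $-\partial_2$, to the symbol. Here $\partial_i=\partial/\partial s_i$.

We need a crude estimate valid everywhere, and a fine one near the diagonal.

\begin{lemma}\label{far}
Fix constants $C_0$ and $k_0$. Let $\Phi=e^EU$ with $U>0$. Let $\mu\ge-C_0\bar h$ be a number, and put
$$\delta=\bar h+(\min\{|\mu|,1\}/\ell)^{1/2},\qquad s=V+\mu,\qquad\bar s=\min\{s,1\}.$$
Suppose that, for $m=1,\dots,4$, the $m$th derivatives of $(i,j)\mapsto\log U(a+i,b+j)+\mu(i+j)$ have absolute value at most $C_0\delta^m$ on $[0,k_0+4]^2$.
\begin{enumerate}
\item[(i)] There is $C_1=C_1(C_0)$ such that $\cL\Phi\gtrsim\bar s^4\Phi$ if $s\ge C_1\bar h$.
\item[(ii)] Suppose $V\le1$ and $s\gtrsim\bar h$. If $R\supseteq S$ extends beyond exactly two sides of $S$, and $j=\phi(R)-\phi(S)\le k_0$, then $p^{j/2}|\cM\Phi(S,R)|\lesssim\ell^{1-j/2}\,\bar s^4\,\Phi(S)$.
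\end{enumerate}
\end{lemma}

\begin{proof}
Write
$$T_1^iT_2^j\Phi=\Phi\,e^{i(g(y)-s)+j(g(x)-s)}\,\Upsilon(i,j),\qquad\delta_*=\delta+e^{-y_*}\ell_*^{-1/2}+1/\ell_*\lesssim1 .$$
For $m\ge2$ we have $\nabla^mE=O(e^{-2y_*}\ell_*^{1-m})$. So $\Upsilon(0,0)=1$, and the $m$th derivatives of $\Upsilon$ are $O(\delta_*^m)$ for $m\le4$.

For $s>0$, the symbol $A$ lies between $1-e^{-s}$ and $1-e^{-2s}$, and its coefficients are bounded. The symbol $\sqrt pB$ has coefficients $O(\delta_*)$. Insert the Taylor expansion of $\Upsilon$, with remainder of order four, into (\ref{L}). This gives
$$\cL\Phi/\Phi=A_1^2A_2^2+O\big(e^{-s}\delta_*(\bar s+\delta_*)^3\big),$$
with the symbols evaluated at $s_1=s_2=s$. The factor $e^{-s}$ is present because only terms with $(i,j)\ne(0,0)$ contribute to the error.

This proves (i) when $s$ exceeds a large constant. Otherwise $V$ is bounded, and (\ref{V}) gives
\begin{equation}\label{delta}
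\delta_*\lesssim\bar h+(\bar s/\ell)^{1/2}.
\end{equation}
The right side is $O(C_1^{-1/2}\bar s)$, so (i) follows for large $C_1$.

In (ii), the bound (\ref{delta}) again holds, so $\delta_*\lesssim\bar s$. Also $\ell_*\asymp\ell$. For $1\le i\le k_0$, the symbol of $p^{i/2}Y_i$ has coefficients $O(\bar s\,\ell^{(1-i)/2})$. Each term of the product formula contains two such factors, and two factors $A$ or $\sqrt pB$. By the same Taylor expansion, each of the latter contributes $O(\bar s)$.
\end{proof}

Define
$$Z(s_1,s_2)=s_1^2s_2^2-4ws_1s_2+2w^2,\qquad Z_0(s)=Z(s,s).$$
The largest root of $Z_0$ is $h$. The function $Z_0$ is convex on $[h/2,\infty)$, and
$$Z_0'(h)=4\sqrt2\,wh,\qquad\frac{Z_0''(h)}{2Z_0'(h)}=\frac{\sqrt2+3/2}h .$$
Put $m_0=(2-r(x))^2(2-r(y))^2$, and define $\cR_\nu U$ by
$$\cL\Psi[\nu,U]=m_0\,Z_0'(h)\,\Psi[\nu,1]\;\cR_\nu U .$$

\begin{lemma}\label{central}
Fix $C_0$. Suppose that $\eps$ is small enough and $\xi^2\le C_0/\eps$. Let $\nu$ be any function for which $|\nu|$ is regular near $n$, with $-\omega\le\nu(n)\le C_0h$. Then:
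\begin{enumerate}
\item[(i)] $|\cR_0u_0|\le C_*\eta h$, where $C_*$ is an absolute constant;
\item[(ii)] $\cR_0f\ge(\xi^2/2-2)\,\omega f$;
\item[(iii)] there is $t\in[1/2,C]$ such that $\cR_\nu U-\cR_0U=\nu\,(tU+O(\eps^{1/4}u))$ for both $U=u_0$ and $U=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first expand the symbol. Note that $d^2/\ell^2\asymp\eps^3\xi^2$ is small. Let $s_1,s_2$ be complex numbers of size $O(h)$. All errors below are analytic in $s_1,s_2$, so by Cauchy's estimates each differentiation of an error costs a factor $O(1/h)$.

Since $rh\lesssim\sqrt q$ and $h^2\lesssim\eta$, the formulas (\ref{AB}) give
$$\frac A{2-r}=s(1-s)+O(\eta h),\qquad\frac{\sqrt p\,B}{2-r}=\sqrt\kappa\,(1-s)+O(\eta h).$$
Here $r$ and $\kappa$ are evaluated at $y$ or at $x$. The geometric mean of these two values of $\kappa$ is $\kappa(1+O(\eps^3\xi^2))$. The third term of (\ref{L}), and the terms in $p^3$ and $p^4$, are $O(\sqrt q\,h^4)$. So the symbol of $\cL/m_0$ is
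\begin{equation}\label{sym0}
(1-2s_1-2s_2)(s_1^2s_2^2-4\kappa s_1s_2+2\kappa^2)+O(\eta h^4(1+\xi^2)).
\end{equation}

Now write $T_1^iT_2^je^E=e^Ee^{i(g(y)-V)+j(g(x)-V)}\Upsilon(i,j)$. Taylor's theorem gives
$$\log\Upsilon=-\gamma ij-vd\,(i^2-j^2)+\frac v3(3i^2j+3ij^2-i^3-j^3)+\cdots .$$
The omitted terms of degree $m\le5$ have coefficients $O(\eps^3h^m(1+\xi^2))$, and the remainder is $O(h^6)$. Let $\sigma$ be the symbol of $\cL/m_0$ after the coefficient of $T_1^iT_2^j$ has been multiplied by $\Upsilon(i,j)$. We obtain $\sigma$ by applying $\Upsilon(-\partial_1,-\partial_2)$ to (\ref{sym0}).

Because $w=\kappa+\gamma$, the operator $e^{-\gamma\partial_1\partial_2}$ maps the second bracket in (\ref{sym0}) to $Z$. It maps $(s_1+s_2)$ times that bracket to $(s_1+s_2)Z-\gamma(\partial_1+\partial_2)Z$. The other two terms of $\log\Upsilon$ matter only to first order, since $vd=O(\eps^{3/2}|\xi|h^2)$ and $v=O(\eps^2h^3)$. Therefore
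\begin{equation}\label{sym}
\begin{split}
\sigma={}&(1-2s_1-2s_2)Z+2\gamma(\partial_1+\partial_2)Z\\
&+2vd\,(s_1^2-s_2^2)-4v(s_1+s_2)+O(\eta h^4(1+\xi^2)).
\end{split}
\end{equation}
For smooth $\tilde U$, another use of Taylor's theorem gives
\begin{equation}\label{diffop}
\cL(e^E\tilde U)=m_0e^E\big[\sigma(V-\partial_a,V-\partial_b)\tilde U+O(\sup|\nabla^6\tilde U|)\big].
\end{equation}
Here $\sigma$ is expanded to degree five in the derivatives. All its coefficients, including $V$, are frozen at $(a,b)$, and the supremum is over $[a,a+4]\times[b,b+4]$. We apply this with $\tilde U=U\exp(-\int(\mu_0+\nu))$. The remainder then has relative size $h^6\lesssim\eps^4h^4$.

(i) We may assume that $\xi^2\le3/\eps$, as otherwise $u_0$ vanishes at all the points involved. The cutoff in $u_0$ contributes $O(\eps^{10}h)$, and we ignore it. Every polynomial in $\xi$ times $e^{-\xi^2/2}$ is bounded, so the error in (\ref{sym}) contributes $O(\eta h)$.

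Write $s_1=h+\tilde s-\partial_d$ and $s_2=h+\tilde s+\partial_d$, where $\tilde s=V-h-\partial_n$. Then
$$Z=2\sqrt2\,wY+Y^2,\qquad\text{where }Y=s_1s_2-h^2=2h\tilde s-\partial_d^2+\tilde s^2 .$$
We have $\partial_d^2=2h\omega\,\partial_\xi^2$, and $\tilde s$ acts as $\omega(\xi^2-1)+\theta+(W'/W)\xi\partial_\xi$ up to smaller terms. Repeated $n$-derivatives also fall on $\mu_0$, which contributes $-\frac12Z_0''(h)h'$.

Divide by $Z_0'(h)$, and recall that $\omega=\eps h$, $1/\ell\asymp\eps^2h$ and $v=2h\omega^2$. Up to $O(\eta h)$, we find that $\cR_0u_0$ equals
\begin{align*}
&\omega(\xi^2-1-\partial_\xi^2)\big[(1+J)e^{-\xi^2/2}\big]+\Big[\theta-\frac{W'}W\xi^2-\Big(\sqrt2+\frac32\Big)\frac{h'}h+2\gamma\Big]e^{-\xi^2/2}\\
&\qquad+\frac{\omega^2}h\Big[\frac12(\xi^2-1)^2+\frac\tau{\sqrt2}(2-4\xi^2)+2\sqrt2\,\tau\xi^2-2\sqrt2\,\tau\Big]e^{-\xi^2/2}.
\end{align*}
The four terms in the last bracket come from $\tilde s^2$, from $Y^2$, from $2vd(s_1^2-s_2^2)$ and from $-4v(s_1+s_2)$, in that order. For the second of them, freezing the coefficients means using
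$$\big[(\xi^2-1)^2-2(\xi^2-1)\partial_\xi^2+\partial_\xi^4\big]e^{-\xi^2/2}=(2-4\xi^2)e^{-\xi^2/2}.$$
The term $2(s_1+s_2)Z$ of (\ref{sym}) contributes only $O(\eps h^2)=O(\eta h)$.

The last bracket simplifies to $\frac12(\xi^2-1)^2-\sqrt2\,\tau$. The first term of the expression is $\omega(2\xi\partial_\xi J-\partial_\xi^2J)e^{-\xi^2/2}$. By (\ref{J}) and the definition of $\theta$, the whole expression vanishes.

(ii) Now $\tilde U$ depends only on $n$, so the term in $s_1^2-s_2^2$ vanishes. Since $f$ is regular and $\eta\lesssim\eps^2$,
$$\cR_0f/f=Z_0(V+\mu_0)/Z_0'(h)+O(\eps\omega(1+\xi^2)).$$
By convexity, the first term is at least $V+\mu_0-h=\omega(\xi^2-1)+O(\eps\omega(1+\xi^2))$.

(iii) Normalise the exponential factor in $\tilde U$ to be $1$ at $n$. By (\ref{uder}), the presence of $\nu$ changes each derivative of order $m\le5$ of $\tilde U$ by
$$(-1)^m\big((h+\nu)^m-h^m\big)U+O(\eps^{1/4}|\nu|h^{m-1}u).$$
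It changes the sixth derivatives by $O(|\nu|h^5u)$. By (\ref{sym}), $\sigma=Z+O(\eps h^4)$. So (\ref{diffop}) gives the claim, with
$$t=\frac{Z_0(h+V+\nu)-Z_0(h+V)}{\nu Z_0'(h)} .$$
This lies in $[1/2,C]$ by convexity.
\end{proof}

From now on $K_0$ is fixed, with $K_0\ge C_*+1$. Note that $\omega f=K_0\eta h$.

\begin{proof}[Proof of Proposition \ref{super}]
By (\ref{uder}) and the bounds on the derivatives of $\nu$, the function $\Psi$ satisfies the hypothesis of Lemma \ref{far} with $\mu=\mu_0+\nu$. The constant $C_0$ does not depend on $K$. So we are done if $V+\mu\ge C_1\bar h$.

Otherwise, (\ref{nu}) forces $\eps$ to be as small as we wish, provided $K$ is large. Then $V,\nu\lesssim h$, and so $\xi^2\lesssim1/\eps$. Lemma \ref{central} gives
$$\cR_\nu u\ge\eta h\big[K_0(\xi^2/2-2)-C_*\big]+\nu u/4 .$$
The bracket is positive if $\xi^2\ge6$. If $\xi^2<6$, then $u\ge c$, and (\ref{nu}) shows that the last term dominates for large $K$. In both cases $\cR_\nu u\ge\nu u/8\gtrsim\eps^3hu$. Since $\bar s\asymp h$ and $Z_0'(h)\asymp h^3$, the first inequality follows. The others hold because $\eps\gtrsim\ell^{-1/4}$ and $\bar s\gtrsim1/\ell$.
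\end{proof}

\begin{proof}[Proof of Proposition \ref{sub}]
Choose $K_1$ large, and then $K_2$ large. Put
$$\chi_1=\chi(q(n-n_1)+K_2),\qquad\nu^-=K_1\big(q(1-\chi_1)-\eta h\chi_1\big),\qquad\Psi^-=\Psi[\nu^-,\chi_1u_0-f].$$
This function is decaying. Also $\Psi^-(K_2,K_2)\asymp e^{2G(qK_2)/q}\asymp q^{-K_2}$.

Suppose first that $2K_2\le n\le n_1-K_2/q$. Here $\chi_1=1$, and $\eps$ and $f$ are as small as we wish. In particular $-\omega\le\nu^-<0$. If $V$ exceeds a large multiple of $h$, then $u_0$ vanishes nearby, and Lemma \ref{far}(i) applied to $\Psi[\nu^-,f]$ gives $\cL\Psi^-\le0$. If not, Lemma \ref{central} gives
$$\cR_{\nu^-}(u_0-f)\le\eta h\big[C_*-K_0(\xi^2/2-2)-\tfrac14K_1\max\{u_0,0\}+CK_1f\big].$$
We may assume that $CK_1f\le1$. The bracket is then non-positive for $\xi^2\ge6$ by the choice of $K_0$, and for $\xi^2<6$ by the choice of $K_1$.

Next, if $n\ge n_1+C/q$ with $C$ large, then $\chi_1=0$, $\nu^-=K_1q$ and $\bar h\le2q$. Lemma \ref{far}(i) again gives $\cL\Psi^-\le0$.

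In the remaining range of $n$ we have $\bar h\asymp q$, where constants may now depend on $K_1$ and $K_2$. If $q|d|$ is large enough, then $u_0$ vanishes nearby and $V/q$ is large by (\ref{V}). So Lemma \ref{far}(i) applies once more. The rectangles that are left lie in $\cW$. There $E=2\lambda/q+O(1)$, and $\int_2^n\nu^-=O(1)$. Hence the $j$th derivatives of $\Psi^-$ are $O(q^j/\rho)$, and (\ref{flat}) finishes the proof.
\end{proof}

\section{Merging}\label{smerge}

Proposition \ref{identity} describes local growth only. We now show that the same function $\Psi$ controls the full model. Let
$$\Sigma_n=\sum_{\phi(S)\le n}F(S)\,\cL\Psi(S),$$
where the sum contains one rectangle from each translation class. Note that $p\Psi(1,1)\lesssim1$.

\begin{prop}\label{merge}
If $c_0$ is small enough and $K$ is large enough, then $\Sigma_{n_1}\le2p\Psi(1,1)$. Moreover, every $S$ with $\phi(S)\le n_1$ satisfies
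\begin{equation}\label{half}
\sum_{S'}F(S'|S)\,\cM\Psi(S,S\vee S')\le\tfrac12\cL\Psi(S),
\end{equation}
where the sum is over all merges $(S,S')$.
\end{prop}

The first lemma bounds the gain from a merge, and the second compares it with the cost. For $2\le n'\le n\le n_1$, let
$$\Xi(n,n')=\exp\int_n^{n+n'}(\Gamma-\nu_0).$$

\begin{lemma}\label{gain}
Let $S\subseteq R$, with $\phi(S)=n$ and $\phi(R)\le n+n'$. Then
$$\cM\Psi(S,R)\lesssim\Psi(R)\lesssim\ell^C\,\Xi(n,n')\,\Psi(S).$$
If $n'$ is bounded, the factor $\ell^C$ may be omitted.
\end{lemma}

\begin{proof}
By (\ref{E}) and (\ref{uder}), enlarging a rectangle of semi-perimeter at least $n$ by one line multiplies $\Psi$ by at most $C(q\ell)^{-1/2}$. In the product formula, a monomial goes at most two steps beyond $R$ on each side. When it goes beyond $R$ on some side, it carries a factor $1-e^{-y}\le q\ell$ or $1-e^{-x}\le q\ell$, or else it goes one step and carries a factor $\sqrt p$. This proves the first inequality.

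By (\ref{E}) and $\mu_0\ge-C/\ell$,
$$\log\frac{\Psi(R)}{\Psi(S)}\le\int_n^{\phi(R)}(\Gamma-\nu_0)+\frac{Cn'}\ell+\log\frac{u(R)}{u(S)} .$$
The last two terms are $O(\log\ell)$, and they are $O(1)$ if $n'$ is bounded. For small $q$ we have $\Gamma\ge\nu_0$ on $[2,1/q]$, and $\int_{1/q}^\infty\nu_0\le1$. Since $\Gamma>0$, raising the upper limit to $n+n'$ costs at most $1$.
\end{proof}

\begin{lemma}\label{cost}
Let $c_0$ be a small absolute constant. Suppose that $\phi(S')=n'\le n\le n_1$ and $F(S')\cL\Psi(S')\le2p\Psi(1,1)$. Then
$$F(S')\,\Xi(n,n')\lesssim\exp\Big(C\sqrt{\ell'}-c\,\ell'\log(1+\ell/\ell')\Big).$$
\end{lemma}

\begin{proof}
We have $\int_2^{n'}(\mu_0+K\nu_1)\lesssim\sqrt{\ell'}$ and $u(S')\gtrsim\ell'^{-1/2}$. So Proposition \ref{super} and (\ref{E}) give
$$F(S')\lesssim\exp\Big(C\sqrt{\ell'}-\int_0^{n'}\big[g(qj/2)-\nu_0(j)\big]\,dj\Big).$$
Since $|\nu_0'(j)|\le2c_0/j$ and $\int_{1/q}^\infty\nu_0\le1$,
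$$\int_0^{n'}\big[\nu_0(j)-\nu_0(n+j)\big]\,dj\le2c_0\int_0^{\ell'}\log(1+\ell/j)\,dj+2 .$$
Now apply Lemma \ref{slack}, and take $4c_0$ smaller than the constant in that lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{merge}]
We use induction on $n$, starting from $\Sigma_1=0$. Assume that $\Sigma_n\le2p\Psi(1,1)$. We first prove (\ref{half}) for $\phi(S)=n$. Lemma \ref{cost} applies to every $S'$ in the sum. Constants $k_0$, $n_0$ and $K$ will be chosen in that order. Write $n'=\phi(S')$, and suppose for now that $n\ge n_0$.

\emph{Large merges: $n'>k_0$.} There are $O(n^4)=O(\ell^5)$ choices of $S'$. If $k_0$ is large, the bound in Lemma \ref{cost} is at most $C(\ell/k_0)^{-ck_0/2}$. So for any fixed exponent $C'$ we can choose $k_0$ such that
\begin{equation}\label{large}
\sum_{S':\,n'>k_0}F(S')\,\ell^{C'}\,\Xi(n,n')\lesssim\ell^{-10}.
\end{equation}
Take $C'$ to be the exponent in Lemma \ref{gain}. Large merges then contribute $O(\ell^{-10}\Psi(S))$.

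\emph{Small merges: $n'\le k_0$.} A single site within distance $2$ of $S$ lies in $S\cup\partial S$. Together with (b), this gives
$$F(S'|S)\lesssim p^i,\qquad\text{where }i=\max\{2,n'/2\}.$$
If $V>1$, then $\bar s=1$. There are $O(n)$ choices of $S'$. By Lemma \ref{gain}, each contributes at most $Cp^i(q\ell)^{-n'/2}\Psi(S)\le C\ell^{-2}\Psi(S)$. The total is $O(\ell^{-1}\log\ell)\,\Psi(S)$.

If $V\le1$, then both sides of $S$ exceed $k_0$, by (\ref{V}) and the choice of $n_0$. Suppose that the rows of $S'$ all lie among those of $S$. Then the first or last column of $S'$ lies in $S\cup\partial S$, and $F(S'|S)=0$ by (b). The same holds with rows and columns exchanged. So only $O(1)$ rectangles $S'$ contribute, all near the corners of $S$. For each of them, $S\vee S'$ extends beyond exactly two sides of $S$, by at most $2i$ steps in total. By Lemma \ref{far}(ii) and $p\le1/\ell$, the total is $O(\ell^{-1})\,\bar s^4\Psi(S)$.

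Altogether, the left side of (\ref{half}) is $O(\ell^{-1}\log\ell)\,\bar s^4\Psi(S)$. Proposition \ref{super} now gives (\ref{half}), provided $n_0$ is large.

If $n<n_0$, there are boundedly many merges. Each has $F(S'|S)\lesssim p^{n'/2}$ and $\Xi(n,n')\lesssim q^{-n'/2}e^{-\nu_0(2n_0)}$. Since $\nu_0(2n_0)\to\infty$ as $K\to\infty$, we obtain (\ref{half}) by taking $K$ large.

We now bound $\Sigma_{n+1}$. Apply Lemma \ref{chain} to an internally spanned rectangle $R$ with vacant frame, and consider the last step of the sequence. We get
\begin{align*}
F(R)e^{-q|\partial R|}\le{}&\sum_{\bx\in R}p\,\PP(\cC(\bx)=R)\\
&+\sum_{(S,S'):\,S\subsetneq R}F(S)\,F(S'|S)\,\PP\big(\partial S\vac,\ \cC(S\vee S')=R\big).
\end{align*}
The factors in each product refer to disjoint sets of sites. Multiply by $\varphi_\Psi(R)\ge0$, and sum over the translation classes with $\phi(R)\le n+1$. Translation invariance, Proposition \ref{identity} and (\ref{half}) give
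$$\Sigma_{n+1}\le p\Psi(1,1)+\tfrac12\Sigma_n\le2p\Psi(1,1).\qedhere$$
\end{proof}

\section{Upper Bound}\label{supper}

All constants, including $K$, are now fixed. By (\ref{E}) and the definition of $\rho$,
\begin{equation}\label{end}
\rho\,\Psi(R)\gtrsim1\qquad\text{if }|\phi(R)-n_1|\le2/q .
\end{equation}

Let $\Phi=\chi(q(n-n_1))$. Then $\varphi_\Phi(R)=1$ if $\phi(R)\le n_1$, and $\varphi_\Phi(R)=0$ if $\phi(R)\ge n_1+2/q$. In between we have $\eps\asymp1$. So (\ref{flat}), (\ref{V}), (\ref{end}) and Proposition \ref{super} give $|\cL\Phi|\lesssim\bar s^4\lesssim\rho\,\cL\Psi$ there. Hence
$$\varphi_\Phi(R)\le\mathbf 1[\phi(R)\le n_1]+C\rho\,\varphi_\Psi(R)\qquad\text{for all }R .$$
Apply Proposition \ref{identity} to both $\Phi$ and $\Psi$. For $S\subseteq\tilde S$ with $\phi(\tilde S)\le n_1$, we obtain
\begin{align}
\PP\big(\phi(\cC(\tilde S))>n_1\big)&\lesssim\rho\,\Psi(\tilde S),\label{reach1}\\
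\PP\big(\partial S\vac,\ \phi(\cC(\tilde S))>n_1\big)&\lesssim\rho\,\cM\Psi(S,\tilde S).\label{reach2}
\end{align}
If $S,S'$ are within distance $2$, with semi-perimeters $n'\le n\le n_1$, we also have
\begin{equation}\label{reach3}
\PP\big(\phi(\cC(S\vee S'))>n_1\big)\lesssim\rho\,\ell^{C'}\,\Xi(n,n')\,\Psi(S).
\end{equation}
When $\phi(S\vee S')\le n_1$, this follows from (\ref{reach1}) and Lemma \ref{gain}. Otherwise, apply (\ref{end}) and Lemma \ref{gain} to a rectangle $R\supseteq S$ with $\phi(R)=\lfloor n_1\rfloor$. This shows that the right side of (\ref{reach3}) is bounded below.

\begin{proof}[Proof of the upper bound in Theorem \ref{droplet}]
We claim that, for $\phi(S)\le n_1$,
\begin{equation}\label{allmerges}
\sum_{S'}F(S'|S)\,\PP\big(\partial S\vac,\ \phi(\cC(S\vee S'))>n_1\big)\lesssim\rho\,\cL\Psi(S).
\end{equation}
For the terms with $\phi(S\vee S')\le n_1$, use (\ref{reach2}) and (\ref{half}). For the other terms with $\phi(S')>k_0$, use (\ref{reach3}), (\ref{large}) and Proposition \ref{super}. In the remaining terms, $\phi(S)\ge n_1-k_0$. Then $\PP(\partial S\vac)\asymp q^4\lesssim\rho\,\cL\Psi(S)$, and the numbers $F(S'|S)$ sum to $O(n_1p^2)=O(1)$. This proves (\ref{allmerges}).

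If $\cD(Q,k)$ occurs, then $Q$ contains an internally spanned rectangle with semi-perimeter greater than $n_1$. Apply Lemma \ref{chain} to it, and consider the first term of the sequence whose semi-perimeter exceeds $n_1$. Either it is the local cluster of an occupied site of $Q$, or it arises from a merge $(S,S')$ in which $S$ meets $Q$ and $\phi(S)\le n_1$. Each translation class contains $O(|Q|)$ such rectangles $S$. By (\ref{reach1}), (\ref{allmerges}) and Proposition \ref{merge},
$$\PP(\cD(Q,k))\lesssim|Q|\,\rho\,\big(p\Psi(1,1)+\Sigma_{n_1}\big)\lesssim|Q|\,\rho .$$
Proposition \ref{integrals} completes the proof.
\end{proof}

\section{Lower Bound}\label{slower}

Call a site $\bx$ a \emph{seed} if it is occupied and $\cC(\bx)$ is infinite.

\begin{lemma}\label{seed}
The probability that a given site is a seed is of order $\rho$.
\end{lemma}

\begin{proof}
The upper bound follows from (\ref{reach1}). For the lower bound, let $S_0$ be a square of side $K_2$. On $\cW$ we have $e^{-q|\partial S|}\asymp q^4$. So Propositions \ref{identity} and \ref{sub} give
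\begin{equation}\label{inW}
q^{-K_2}\lesssim\Psi^-(S_0)=\EE\,\varphi_{\Psi^-}(\cC(S_0))\lesssim\rho^{-1}\,\PP(\cC(S_0)\in\cW).
\end{equation}
We show that a cluster which becomes this large has a chance bounded below of being infinite.

Let $S_0=Q_0\subset Q_1\subset\cdots$ be fixed rectangles that exhaust $\mathbb Z^2$, growing by one line at a time. Let $\cC_i$ be the local cluster of $S_0$ in the configuration $X\cap Q_i$. On the event in (\ref{inW}), there is a first $i$ for which both sides of $\cC_i$ are at least $n_1/2-C/q$. Condition on $i$ and on $\cC_i=S$. This conditioning involves only sites of $Q_i\cap(S\cup\partial S)$. Since $\cC_i\ne\cC_{i-1}$, the rectangle $S$ meets the last line added. By symmetry, suppose that this is the east column of $Q_i$.

Let $m=\lceil1/q\rceil$, and require the following.
\begin{itemize}
\item The $m$ columns adjoining $S$ on the east are traversable.
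\item One of the $m$ sites at distance $2$ directly above these columns is occupied.
\item From the resulting rectangle, successive strips of $m$ lines, added alternately on the north and on the east, are all traversable.
\end{itemize}
These events use disjoint sets of sites. Each of those sites lies either east of $Q_i$ or at least three rows above $S$, so the events are independent of the conditioning. They imply that $\cC(S_0)$ is infinite. The lines of the $j$th strip have length at least $n_1/2+(j/2-C)/q$. So by (d), all the events occur with probability at least $c\exp(-C\sum_je^{-j/2})\gtrsim1$.

Thus $\cC(S_0)$ is infinite with probability at least $c\rho q^{-K_2}$. Independently, a given diagonal of $S_0$ is fully occupied with probability $p^{K_2}$. When both events occur, an end of that diagonal is a seed.
\end{proof}

It remains to show that a droplet does not usually contain many seeds.

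\begin{proof}[Proof of the lower bound in Theorem \ref{droplet}]
Let $N$ be the number of seeds in $Q$ at distance more than $k+1$ from its complement. The local growth from such a seed passes through a rectangle with long side $k$ or $k+1$, and this rectangle lies in $Q$. So $N\ge1$ implies $\cD(Q,k)$. By Lemma \ref{seed}, $\EE N\asymp|Q|\rho$. By the Cauchy--Schwarz inequality, it is enough to prove that $\EE N(N-1)\lesssim|Q|\rho$.

Let $\bx\ne\by$ be seeds. Grow a rectangle from each, one occupied site at a time, always extending a rectangle of smaller semi-perimeter. Stop as soon as the two rectangles are within distance $2$, or one has semi-perimeter greater than $n_1-2$. Call the final rectangles $S$ and $S'$, with semi-perimeters $n\ge n'$. Then $n-2\le n'$ and $n\le n_1$.

Before we stop, a site added to one rectangle cannot lie in the other. So $S$ and $S'$ are internally spanned by disjoint sets of sites, and by BK this has probability at most $F(S)F(S')$. Propositions \ref{super} and \ref{merge} give $F(S)\Psi(S)\lesssim\ell^5$, and the same for $S'$.

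Suppose that $S$ and $S'$ are within distance $2$. Then $\cC(S\vee S')$ is infinite, an event that depends only on sites outside $S\vee S'$. By (\ref{reach3}) and Lemma \ref{cost}, a given choice of $(S,S',\bx,\by)$ has probability at most
$$C\rho\,\ell^{C'}\cdot F(S)\Psi(S)\cdot F(S')\,\Xi(n,n')\lesssim\rho\,\ell^Ce^{-c\ell}.$$
For each $n$ there are $O(|Q|n^C)$ choices. Summing over $n\le n_1$ gives $O(|Q|\rho)$.

Otherwise $n,n'\ge n_1-4$. By (\ref{end}), $F(S)$ and $F(S')$ are then $O(q^{-5}\rho)$. These cases contribute at most $|Q|^2q^{-C}\rho^2=o(|Q|\rho)$.

Therefore $\PP(\cD(Q,k))\gtrsim|Q|\rho$, and Proposition \ref{integrals} completes the proof.
\end{proof}

\end{document}
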